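# On contractions of smooth varieties with large nef value

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\varphi:X\to Z$ be a Fano–Mori contraction of a smooth complex variety, supported by $K_X+rL$. For every $c$ we describe $\varphi$ around a fiber of dimension at most $r+c$, provided $r$ exceeds a constant depending only on $c$. Nothing is assumed about $\dim X$ or about the sections of $L$. We prove that the ring $\bigoplus_{m\in\mathbf Z}\varphi_*L^m$ is a complete intersection whose equations are bounded in number and degree. Consequently a contraction of fiber type has a smooth base, a divisorial contraction is a weighted blow-up with a smooth centre, and a small contraction is, together with its flip, a complete intersection in a toric flip.

## Introduction

This paper concerns the local structure of the maps which the Minimal Model Program and adjunction theory attach to a smooth variety. By a *contraction* we mean a projective morphism $\varphi:X\to Z$ of normal varieties with $\varphi_*\mathcal O_X=\mathcal O_Z$. Following Andreatta and Wiśniewski, we call it *good* when $-K_X$ is $\varphi$-ample. We can then write $K_X+rL\equiv0$ over $Z$, where $L$ is a $\varphi$-ample line bundle and $r>0$ is the *nef value*. A positive dimensional fiber $F$ has dimension at least $r-1$, and the difficulty of describing $\varphi$ grows with $\dim F-r$.

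The known classifications deal with the first few values of this difference. Mori [Mo] treated threefolds, Ando [An] one dimensional fibers, and Kawamata [Ka1] small contractions of fourfolds. Andreatta and Wiśniewski proved that $L$ is spanned when $\dim F<r+1$, and also when $\dim F=r+1$ and $\varphi$ is birational [AW1]. They went on to describe birational contractions of fourfolds with an isolated two dimensional fiber [AW2]. The general problem of local description is set out in their survey [AW3], and further boundary cases are treated in [BS], [HN] and [AT]. In another direction, Reid [Re] proposed studying a flip through a $\mathbf Z$-graded ring, and Brown [Br] studied the threefold flips for which this ring is assumed to be a hypersurface.

We treat all values of $\dim F-r$, at the price of taking $r$ large. The dimension of $X$ remains arbitrary, so the fibers may be reducible or non-reduced, and their dimension may jump. The method of [AW2] is to determine the fiber, then its conormal bundle, then its formal neighbourhood. We apply the last two steps to a large linear space inside the fiber.

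Sections 1 and 2 contain the tools, and Section 3 discusses the models which appear in the answer. In Section 4 we bound the base locus of $L$, which allows us to assume that $L$ is spanned. Section 5 produces the linear space, and Section 6 determines its conormal bundle and formal neighbourhood. Section 7 completes the proof of the following statement.

**Theorem.** *For every integer $c\ge0$ there is a number $N(c)$ with the following property. Let $\varphi:X\to Z$ be a good contraction of a smooth variety, supported by $K_X+rL$, and let $F=\varphi^{-1}(z)$. Suppose that*
$$0<\dim F\le r+c,\qquad r\ge N(c).$$
*Then, after completing $Z$ at $z$,*
$$\bigoplus_{m\in\mathbf Z}\varphi_*L^m\ \simeq\ \mathbf C[x_1,\dots,x_p,\ y_1,\dots,y_q,\ t_1,\dots,t_s]^\wedge/(g_1,\dots,g_e).\tag{$*$}$$
*Here $\deg x_i=a_i>0$, $\deg y_l=-b_l<0$, the $t_i$ have degree $0$, and the completion is taken in each degree. The $g_j$ form a regular sequence, have no linear terms, and are homogeneous of degrees $d_j>0$. Moreover*
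$$r=\sum a_i-\sum b_l-\sum d_j,\qquad \sum b_l\le c+1,$$
*and $\sum d_j$ and $\sum(a_i-1)$ are bounded in terms of $c$.*

*Thus $X=\{g=0,\ x\ne0\}/\mathbf C^*$ over the completion. The locus $E$ of positive dimensional fibers is $\{y=0\}$, and it is normal of codimension $q$. Its image $S=\varphi(E)$ is smooth at $z$, with coordinates $t$. The contraction is as follows.*

| $q$ | type | structure |
|---|---|---|
| $0$ | fiber type | $Z$ is smooth, and $X$ is a complete intersection in $Z\times\mathbf P(a_1,\dots,a_p)$ |
| $1$ | divisorial | $Z=\{g(x,1,t)=0\}/\mu_{b_1}$, and $\varphi$ is its blow-up along $S$ with weights $a_i/b_1$ |
| $\ge2$ | small | the flip is $\{g=0,\ y\ne0\}/\mathbf C^*$, with exceptional locus $S\times\mathbf P(b_1,\dots,b_q)$ |

In the setting of adjunction theory the fibers cannot jump.

**Corollary.** *Let $L$ be an ample line bundle on a projective manifold $X$ of dimension $n$, with nef value at least $n-c$. If $n$ is large in terms of $c$, then for the nef value morphism $S$ is smooth, $E\to S$ is flat, and all fibers of $E\to S$ are normal weighted complete intersections.*

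The case in which $Z$ is a point is that of Fano manifolds of fixed coindex. The Theorem is a relative analogue of the Babylonian tower theorems for vector bundles and for subvarieties of bounded degree [BV], [Co], [ESS]. Here, however, no embedding or degree bound is given in advance. Some lower bound on $r$ is necessary, see (3.4). We do not obtain an explicit value of $N(c)$.

## 0. Notation and assumptions

We work over $\mathbf C$ and fix $c$. A quantity is *bounded* if its absolute value is at most a constant depending only on $c$.

(0.1) Throughout, $\varphi:X\to Z$ is a good contraction of a smooth $n$-fold, supported by $K_X+rL$. The fiber $F=\varphi^{-1}(z)$ carries the reduced structure, and
$$0<f:=\dim F\le r+c,\qquad r\ge2c+3 .$$
The variety $Z$ is affine and is shrunk around $z$ whenever convenient. In particular all fibers have dimension at most $f$. We put $R_m=H^0(X,L^m)$ and $R=\bigoplus_{m\in\mathbf Z}R_m$.

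A vector bundle on $\mathbf P^k$ is *split* if it is a sum of line bundles. We write $H^i_*(\mathcal E)=\bigoplus_mH^i(\mathcal E(m))$ and
$$\theta(\mathcal E)=\mathrm{ch}_2(\mathcal E)+\tfrac12c_1(\mathcal E).$$
The number $\theta$ is additive, and $\theta(\mathcal O(a))=a(a+1)/2$.

## 1. Fundamental tools

(1.0) A *log Fano variety of index* $\rho>0$ will mean a projective klt pair $(W,\Delta)$ of dimension $w>0$, with an ample line bundle $L$ such that $-(K_W+\Delta)-\rho L$ is nef. By Kawamata–Viehweg vanishing, $L^m$ has no higher cohomology for $m>-\rho$. So the Hilbert polynomial vanishes for $-\rho<m<0$. Hence $w\ge\rho-1$ and
$$\sum_m h^0(W,L^m)T^m=\frac{h(T)}{(1-T)^{w+1}},\qquad \deg h\le w+1-\rho.\tag{1.0.1}$$

**Lemma (1.1). (Log canonical centres.)** *Let $(Y,\Delta)$ be a klt pair, projective with connected fibers over an affine variety. Let $L$ be relatively ample, with $-(K_Y+\Delta)-\rho L$ relatively nef. Let $\Theta\sim_{\mathbf Q}tL$ be effective, with $\rho-t>1$ and $(Y,\Delta+\Theta)$ lc. Let $V$ be a minimal lc centre lying in a positive dimensional fiber.*

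*Then $H^0(Y,L^m)\to H^0(V,L^m)$ is onto for $m\ge-1$, and $V$ is log Fano of every index $\rho'<\rho-t$. In particular $\dim V\ge\rho-t-1$.*

**Proof.** Since $mL-(K_Y+\Delta+\Theta)$ is relatively ample, $H^1(\mathcal I_V\otimes L^m)=0$ by the vanishing theorem for lc centres [Fj, 11.1]. Sections of $L^{-1}$ vanish on the fiber, so $V$ is not a point. By subadjunction [Ka2], [FG], for every rational $\epsilon>0$ there is a klt pair $(V,\Delta_V)$ with $K_V+\Delta_V\sim_{\mathbf Q}(K_Y+\Delta+\Theta+\epsilon L)|_V$. ∎

A *line* is a map $u:\mathbf P^1\to X$ with $\deg u^*L=1$. For $v\in F$, let $\mathrm{Loc}(v)$ be the union of the lines through $v$.

**Lemma (1.2). (Lines.)** *For all $v,v'\in F$,*
$$\dim\bigl(\mathrm{Loc}(v)\cap\mathrm{Loc}(v')\bigr)\ge2r-2-f.$$
*Every component of $F$ has dimension at least $r-1$.*

**Proof.** Let $\Gamma$ be a chain of smooth rational curves and $u:\Gamma\to F$ a map of $L$-degree $\delta$. By [Ko, II.1],
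$$\dim_{[u]}\mathrm{Hom}(\Gamma,X)\ge n+r\delta.\tag{1.2.1}$$
Once the image of one point is fixed, all deformations stay in $F$. So fixing the images of two points leaves at least $r\delta-f$ parameters. By bend-and-break, a rational curve of degree $\delta\ge2$ therefore breaks while two of its points stay fixed. The fiber $F$ is rationally chain connected [HM], so any two of its points are joined by a chain of lines. Lines cannot break. Hence they form a proper family, and only finitely many pass through two distinct points.

Suppose that $v$ and $v'$ are joined by three lines but $\mathrm{Loc}(v)\cap\mathrm{Loc}(v')=\emptyset$. Consider the lines with two marked points, mapped to $\mathrm{Loc}(v)$ and $\mathrm{Loc}(v')$ respectively. They form a proper family, with a component of dimension $g\ge3r-f-3\ge f$. Let $G$ be its normalization, and let $L_1,L_2$ be the pull-backs of $L$ by the two markings. These are nef, and $L_1+L_2$ is ample because $G\to F\times F$ is finite.

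The two sections are disjoint, so the universal line is $\mathbf P(L_1\oplus L_2)$, with $L$ as tautological bundle. On it
$$L^{g+1}=\sum_iL_1^iL_2^{g-i}>0.$$
So its image in $F$ has dimension $g+1>f$, which is absurd.

Thus any $v,v'$ are the ends of a chain of two lines. We may suppose that the node maps to neither of them: if they lie on one line, take that line twice. The image of the node then moves in dimension at least $2r-f-2$.

Finally, take $v$ on only one component of $F$. The lines through $v$ depend on at least $r-2$ parameters, so they sweep out a subset of dimension at least $r-1$. ∎

(1.3) Since lines exist, $r$ is an integer. By the base point free theorem we may assume $K_X+rL\sim0$. The ring $R$ is finitely generated by [BCHM]. The normal variety $Y=\operatorname{Spec}R$ has dimension $n+1$. Its open subset $U=Y\setminus V(R_{>0})$ is a $\mathbf C^*$-torsor over $X$, and $\mathcal O(U)=R$, so the complement of $U$ has codimension at least 2.

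Sections of negative degree vanish on $F$. Hence $\mathfrak m=m_z\oplus\bigoplus_{m\ne0}R_m$ is a maximal ideal, which we call the *vertex* over $z$. Put $\hat R=R\otimes\hat{\mathcal O}_{Z,z}$. By Gordan's lemma, a monomial of fixed degree with many factors is divisible by a product of many non-constant monomials of degree zero. So the $\mathfrak m$-adic and $m_z$-adic topologies agree on each $R_m$.

**Lemma (1.4).** *Suppose that $L$ is spanned.*

(a) *$H^i(X,L^m)=0$ for $0<i<r-1$ and all $m\in\mathbf Z$.*

(b) *$L^{c+1}$ is $\varphi$-very ample, and in this embedding $F$ is cut out set-theoretically by equations of degree at most $f+2$. In particular $\Omega_X\otimes L^{2c+2}$ is spanned.*

**Proof.** (a) Take general $\sigma_1,\dots,\sigma_r\in R_1$. Their divisors on $X$ have simple normal crossings. A trivialization of $K_X+rL$ gives a generator of $\omega_Y$ of weight $r$.

An invariant divisorial valuation over $Y$ is given on $R_m$ by $\nu+m\xi$. Here $\nu$ is a possibly trivial valuation on $X$, and $\xi\ge0$ because $L$ is spanned. Its log discrepancy is $A_X(\nu)+r\xi>0$. With respect to the pair $(Y,\sum\operatorname{div}\sigma_i)$ it is $A_X(\nu)-\sum\nu(\sigma_i)\ge0$. By equivariant resolution, $Y$ is klt, hence Cohen–Macaulay, and the pair is lc.

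If the sum of $r$ Cartier divisors containing a subvariety is lc, that subvariety has codimension at least $r$ [K+, 18.22]. So $R$ has depth at least $r$ along $V(R_{>0})$. This is the assertion, since $H^i(U,\mathcal O)=\bigoplus_mH^i(X,L^m)$.

(b) There is a finite map $X\to Z\times\mathbf P^f$ given by sections of $L$. Since $L^m$ has no higher cohomology for $m>-r$, the direct image of $\mathcal O_X$ is $(c+1)$-regular. Thus $R_1R_m=R_{m+1}$ for $m\ge c+1$, and $L^{c+1}$ gives a projectively normal embedding over $Z$. The same vanishing shows that its ideal sheaf is $(f+2)$-regular. ∎

## 2. Vector bundles on large projective spaces

The following lemma is a variant of Coandă's theorem on stably extendable bundles [Co]. It places no condition on the rank.

**Lemma (2.1).** *Let $\mathcal E$ be a vector bundle on $\mathbf P^k$, let $\Pi$ be a plane, and put $h=\dim H^1_*(\mathcal E_\Pi)$. If $k\ge2(2^h+3)$, then $H^i_*(\mathcal E)=0$ for $2\le i\le k-2$. Moreover $H^1_*(\mathcal E)$ is generated by at most $h$ elements, lying in degrees in which $H^1_*(\mathcal E_\Pi)\neq0$.*

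**Proof.** Assume first only that $k\ge k_0:=2^h+3$. Let $\Pi=\{y_1=\dots=y_{k-2}=0\}$ and $T=\mathbf C[y]$. Consider the Čech complex of $\bigoplus_m\mathcal E(m)$ on the formal neighbourhood of $\Pi$, for the three standard charts. Its terms are those for $\mathcal E_\Pi$, tensored with $T$ and completed in each degree. Modulo $(y)$ its differential is the one for $\mathcal E_\Pi$. Cancelling the contractible part leaves a complex of graded $T$-modules
$$G^0\xrightarrow{\delta^0}G^1\xrightarrow{\delta^1}G^2,\qquad G^i=H^i_*(\mathcal E_\Pi)\,\hat\otimes\,T .$$
Here $G^1$ is free of rank $h$, and $G^2$ lies in a product of copies of $T$. The construction commutes with restriction to linear subspaces containing $\Pi$. The Koszul complex of $y_1^\nu,\dots,y_{k-2}^\nu$ for $\nu\gg0$ shows that
$$H^1(G)=H^1_*(\mathcal E),\qquad H^2_*(\mathcal E)\subset H^2(G).$$

On any $\mathbf P^3\supset\Pi$ the middle cohomology thus has finite length. So at every point of $\operatorname{Proj}T=\mathbf P^{k-3}$ the ranks of $\delta^0$ and $\delta^1$ add up to $h$. By semicontinuity both are constant, and $K=\ker\delta^1$ defines a subbundle of a split bundle of rank $h$.

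Its Plücker coordinates are at most $2^h$ forms without a common zero. Since $k-3\ge2^h$, one of them is a non-zero constant. Therefore $K$ projects isomorphically onto a coordinate summand, and $G^1=K\oplus K'$ with $K'$ free. As $H^1_*(\mathcal E)$ is a quotient of $K$, the claim on generators follows.

Let $\omega\in G^2$ represent a class of $H^2_*(\mathcal E)$. This module has finite length, so $y_i^\nu\omega=\delta^1(\omega_i)$ with $\omega_i\in K'$, for $i=1,2$ and large $\nu$. Then $y_2^\nu\omega_1=y_1^\nu\omega_2$. Hence $\omega_1$ is divisible by $y_1^\nu$, and $\omega\in\operatorname{im}\delta^1$. This proves $H^2_*(\mathcal E)=0$.

If $H^{i-1}_*$ vanishes on a hyperplane, then multiplication by its equation is injective on $H^i_*(\mathcal E)$, so $H^i_*(\mathcal E)=0$. By induction this gives the vanishing for $2\le i\le k-k_0+2$. When $k\ge2k_0$, the same result for $\mathcal E^*$ and Serre duality give the remaining values of $i$. ∎

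**Proposition (2.2).** *Let $\mathcal E$ be a vector bundle on $\mathbf P^k$, with splitting type $(e_i)$ on a line $\ell$. Suppose that $\sum e_i(e_i+1)$ and $\theta(\mathcal E)$ are bounded, and that $k$ is large in terms of the bounds in the hypotheses.*

(a) *$\mathcal E$ is the cohomology of a monad $\mathcal A\to\mathcal B\to\mathcal C$ of split bundles, whose matrices have no non-zero constant entries. We have $\mathcal B=\mathcal O^{\beta_0}\oplus\mathcal O(-1)^{\beta_1}\oplus\mathcal B'$, and $\mathcal A,\mathcal B',\mathcal C$ have boundedly many summands, all of bounded degree.*

(b) *Suppose also that there is a map $\tau:\mathcal O(-1)^j\to\mathcal E$ such that the induced map $H^0(\mathcal E^*_\ell(-1))\to\mathbf C^j$ has kernel of bounded dimension. Then all summands of $\mathcal C$ have positive degree.*

**Proof.** (a) Take a plane $\Pi\supset\ell$. By restriction to $\ell$, the numbers $h^0$ and $h^2$ of $\mathcal E_\Pi(m)$ are at most those of $\bigoplus\mathcal O_\Pi(e_i+m)$. Riemann–Roch then gives
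$$h^1(\mathcal E_\Pi(m))\le\tfrac12\sum e_i(e_i+1)-\theta(\mathcal E).$$
Beyond the regularity of $\mathcal E_\ell$, this number decreases strictly with $m$ until it vanishes, by Mumford's standard argument. Serre duality gives the same for negative $m$. So $H^1_*(\mathcal E_\Pi)$ has bounded dimension and lies in bounded degrees.

Now apply (2.1) to $\mathcal E$ and $\mathcal E^*$. Horrocks' construction [BH] gives a minimal split monad in which $\mathcal C$ and $\mathcal A^*$ correspond to minimal generators of $H^1_*(\mathcal E)$ and $H^1_*(\mathcal E^*)$. Finally $\theta(\mathcal B)=\theta(\mathcal E)+\theta(\mathcal A)+\theta(\mathcal C)$ is bounded, which bounds $\mathcal B'$.

(b) Since $H^1(\mathcal A(1))=0$, the map $\tau$ lifts to $\tilde\tau:\mathcal O(-1)^j\to\ker(\mathcal B\to\mathcal C)$. The space $H^0(\mathcal E^*_\ell(-1))$ has dimension at least $-c_1(\mathcal E)$, which differs from $\beta_1$ by a bounded amount. Because $h^1(\mathcal C^*_\ell(-1))$ is bounded, a subspace of bounded codimension lifts to
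$$H^0(\mathcal B^*_\ell(-1))=\mathbf C^{\beta_1}\oplus H^0(\mathcal B'^*_\ell(-1)).$$
It follows that the constant matrix $\mathcal O(-1)^j\to\mathcal O(-1)^{\beta_1}$ in $\tilde\tau$ has cokernel of bounded rank.

The map $\mathcal B\to\mathcal C$ kills the image of $\tilde\tau$. So it is already surjective on the sum of $\mathcal O^{\beta_0}$ and boundedly many other summands. A summand of $\mathcal C$ of degree $\le0$ receives the zero map from $\mathcal O^{\beta_0}$. It would therefore give boundedly many forms of positive degree with no common zero on $\mathbf P^k$, which is impossible for large $k$. ∎

## 3. Complete intersections: bounds and examples

(3.1) Suppose that $R_{\mathfrak m}$ is a complete intersection. Lifting a homogeneous basis of $\mathfrak m/\mathfrak m^2$ and using graded Nakayama, we get a presentation $(*)$ of $\hat R$. The $g_j$ form a homogeneous regular sequence without linear terms, so far of arbitrary degrees. The set $U$ is $\{g=0,\ x\ne0\}$, and $F$ is given by $y=t=0$. Along $F$ the conormal sequence of $U$ yields
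$$[\Omega_X]+[\mathcal O]=\sum[L^{-a_i}]+\sum[L^{b_l}]+s[\mathcal O]-\sum[L^{-d_j}].\tag{3.1.1}$$
In particular $r=\sum a_i-\sum b_l-\sum d_j$.

**Lemma (3.2).** *In this situation all $d_j$ are positive, $\sum b_l\le c+1$, and $\sum d_j$ and $\sum(a_i-1)$ are bounded.*

**Proof.** Equations of degree at most 1 vanish on $\{y=t=0\}$. Hence $f+1\ge p-\#\{j:d_j\ge2\}$, and
$$c+1\ge\Bigl[\sum_{d_j\ge2}(d_j-1)-\sum(a_i-1)\Bigr]+\#\{j:d_j=1\}+\Bigl[\sum b_l+\sum_{d_j\le0}d_j\Bigr].\tag{3.2.1}$$

The action on $U$ is free. So for $m\ge2$ the $g_j$ have no common zero other than the origin on the span of the $x_i$ with $m\mid a_i$. Thus at least as many positive $d_j$ as $a_i$ are divisible by $m$. Writing $[d]=(T^d-1)/(T-1)$, we conclude that
$$h(T)=\prod_{d_j\ge2}[d_j]\Big/\prod[a_i]$$
is a product of cyclotomic polynomials. Its degree is the first bracket in (3.2.1), which is therefore non-negative.

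At a point $(x,0,0)\in U$ the differentials $dg_j$ are independent. If $d_j\le0$, then $dg_j$ involves there only those $dy_l$ with $d_j+b_l\ge1$. A non-zero maximal minor therefore matches these $j$ with distinct such $l$. So the second bracket is at least $q$, and $q\le c+1\le f$. If some $d_j\le0$, the $q$ forms $\partial g_j/\partial y_l\,(x,0,0)$ have a common zero on $F$, where $dg_j=0$. This contradicts smoothness.

Now (3.2.1) bounds $\sum b_l$, the number of equations of degree 1, and $\deg h$. So there are finitely many possible $h$. Let $p_a$ and $e_a$ count the variables $x_i$ and the equations of degree $a\ge2$. The polynomial $h$ determines all the differences $e_a-p_a$. Restriction to the variables of degree $a$ gives $p_a\le\sum_{d\ge2a}e_d$. Hence, if $h$ involves any factors, the largest $d_j$ is the largest $a$ with $e_a\ne p_a$. Descending induction on $a$ now bounds all $p_a$ and $e_a$. ∎

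Suppose that $\sigma_0,\dots,\sigma_f\in R_1$ span $L$, and let $\sigma:X\to\mathbf P^f$ be the resulting map. For a line $u$ put
$$\varepsilon(u)=\dim\ker\Bigl(d\sigma:H^0(u^*T_X(-1))\to H^0(u^*\sigma^*T_{\mathbf P^f}(-1))=\mathbf C^{f+1}\Bigr).$$

**Lemma (3.3).** *Let $F^\circ$ be any positive dimensional fiber at whose vertex $R$ is a complete intersection.*

(a) *$\varepsilon(u)$ is bounded for all lines in $F^\circ$.*

(b) *On $F^\circ$ we have $\mathrm{ch}_2(\Omega_X)=(\theta^\circ+r/2)L^2$, with $\theta^\circ$ bounded.*

(c) *On the reduced subset of $F^\circ$ cut out by $r-2c-3$ independent linear combinations of the $\sigma_i$, the restriction of $R_{c+1}$ has bounded dimension.*

**Proof.** Use the presentation $(*)$ at $F^\circ$. On $\{y=t=0\}$ the $\sigma_i$ are linear forms in the variables of degree 1. They have no common zero on $F^\circ$, so they span a subspace of codimension at most $e$ among these forms. With (3.2), this leaves only boundedly many variables on the subset in (c), which proves (c).

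For (a), the bundle $T_U/\mathbf C^*$ is an extension of $T_X$ by $\mathcal O$, and it is contained in $\bigoplus L^{a_i}\oplus\bigoplus L^{-b_l}\oplus\mathcal O^s$. Hence
$$H^0(u^*T_X(-1))\subset\bigoplus H^0(\mathcal O(a_i-1)),$$
and $d\sigma$ acts through the linear forms above. So $\varepsilon(u)\le e+\sum_{a_i>1}a_i$. Part (b) follows from (3.1.1). ∎

**Examples (3.4).** In (i)–(iii) all $a_i$ and $b_l$ equal 1.

(i) Without equations we get projective bundles, smooth blow-ups and standard flips. Kawamata's fourfold flip has $p=3$ and $q=2$.

(ii) For $g=\sum t_ix_i$ the fiber over the origin is $\mathbf P^{p-1}$, and the other positive dimensional fibers are $\mathbf P^{p-2}$. Here $r=p-q-1$ and $f=r+q$. The case $p=3$, $q=0$ is the scroll [AW2, 3.4.0]. Thus jumping fibers occur in each row of the table, with $r$ arbitrarily large.

(iii) Let $g$ be the generic form of degree $d$ in $x$, with coefficients $t$. Then every hypersurface of degree $d$ occurs as a fiber, and so does $\mathbf P^{p-1}$.

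(iv) The Theorem fails for small $r$. In [AW2] there are fourfolds with $r=c=1$ for which $S$ is singular. For $c\ge1$ the Grassmannian $G(2,c+4)$ has $r=c+4$ and dimension $r+c$, so $N(c)>c+4$.

## 4. The base locus of $L$

We first prove a non-vanishing theorem, which Ambro [Am] established for $\rho>w-3$. The estimate on slopes in the next proof is in the spirit of the Kobayashi–Ochiai theorem for foliations [Hö].

**Lemma (4.1).** *Let $W$ be a normal projective variety of dimension $w\geq 2$, and let $L$ be ample with $-K_W\cdot L^{w-1}\ge(w-c)L^w$. Put $j=2c+4$. There is a subvariety $P$ of codimension at most $j$, meeting the smooth locus, such that the rank $N_m$ of $H^0(W,L^m)\to H^0(P,L^m)$ satisfies, for $m\ge1$:*

(a) *$N_m\le3\sqrt m\,w^m/m!$ if $w$ is large in terms of $m$ and $c$;*

(b) *$h^0(W,L^m)\le\nu^jN_m$ if no non-zero section of $L^m$ vanishes to order $\nu$ along $P$.*

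**Proof.** Let $\mu_1\ge\dots\ge\mu_w$ be the Harder–Narasimhan slopes of $T_W$ with respect to $L$, normalized so that $L$ has slope 1. Then $\sum\mu_i\ge w-c$. Let $\mathcal F$ be a step of the filtration, of rank $p$, with $\mu_p>0$. Comparison of slopes shows that the bracket $\Lambda^2\mathcal F\to T_W/\mathcal F$ vanishes, so $\mathcal F$ is a foliation. Let $N_m$ be the rank of restriction of $H^0(W,L^m)$ to a very general local leaf.

Restrict to a very general complete intersection curve of high degree. By the Mehta–Ramanathan theorem the slopes are preserved. The subsheaf generated by $H^0(W,L^m)$ in the bundle of high order jets along the leaves has rank $N_m$ and non-negative degree. Its graded pieces are subsheaves of the bundles $S^i\mathcal F^*\otimes L^m$. The slopes of these bundles are $m-\langle\mu,\alpha\rangle$ for $\alpha\in\mathbf N^p$, $|\alpha|=i$. Hence:

(4.1.1) *There are $N_m$ distinct points $\alpha\in\mathbf N^p$ on which the mean of $\langle\mu,\alpha\rangle$ is at most $m$.*

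First take for $\mathcal F$ the part with slopes $>1$, and let $m\to\infty$. The mean is smallest when the points fill a simplex $\langle\mu,\alpha\rangle\le\text{const}$. Thus
$$N_m\le(1+o(1))\frac{(1+1/p)^p\,m^p}{p!\,\mu_1\cdots\mu_p}.$$
The Zariski closure of the leaf has dimension at least $p$, so $N_m\ge(1+o(1))m^p/p!$. Therefore $\mu_1\cdots\mu_p<3$. This gives $\sum_{\mu_i>1}(\mu_i-1)<2$, and so $\sum_{\mu_i<1}(1-\mu_i)\le c+2$.

Now take for $\mathcal F$ the part with slopes $\ge1/2$. It has corank at most $j$. Let $P$ be the closure of a very general leaf, and put $\eta=m/w$. By (4.1.1) and Jensen's inequality,
$$N_m\eta^m\le\prod_{i\le p}(1-\eta^{\mu_i})^{-1}.$$
For $1/2\le\mu\le1$, convexity gives $\eta^\mu\le\eta+2(1-\mu)\sqrt\eta$. So $\sum_{i\le p}\eta^{\mu_i}\le m+o(1)$ as $w\to\infty$, and $N_m\le(w/m)^m\exp(m+o(1))$. Stirling's bound gives (a).

For (b), take local coordinates in which the leaves are $u=\text{const}$, ours being $u=0$. Choose $N_m$ sections $s_a$ which restrict to a basis on all nearby leaves. Every section is $\sum A_a(u)s_a$, with holomorphic $A_a$. Requiring all $A_a$ to vanish to order $\nu$ at 0 imposes at most $\nu^jN_m$ linear conditions. It forces the section to vanish to order $\nu$ along $P$. ∎

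**Proposition (4.2). (Non-vanishing.)** *Let $W$ be log Fano of index $\rho$ and dimension $w\le\rho+c$. If $\rho$ is large in terms of $c$, then $H^0(W,L)\ne0$.*

**Proof.** Suppose there is a sequence of counterexamples with $\rho\to\infty$. Choose it so that $\limsup(w-\rho)$ is within $1/4$ of the infimum over all such sequences. This infimum is at least $-1$.

We may then assume that $(W,\Delta+\Theta)$ is klt for all effective $\Theta\sim_{\mathbf Q}tL$ with $t\le1/2$. Otherwise (1.1) would give counterexamples of dimension at most $w-1$ and index $\rho-3/5$, contrary to the choice of the sequence. Take $P$ and $j$ from (4.1). No non-zero section of $L^m$ can vanish to order $2jm$ along $P$, so
$$h^0(W,L^m)\le(2jm)^jN_m.\tag{4.2.1}$$

Fix a large multiple $M$ of $j$. Consider all sections of $L^m$, $1\le m\le M$, which vanish on $P$. If they are all zero, put $V=W$. Otherwise their $(M!/m)$-th powers span a subsystem of $|L^{M!}|$ with log canonical threshold at most $j$. Let $V$ be a minimal lc centre at this threshold, lying in the base locus.

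By (1.1), $V$ is log Fano of index $\rho-jM!-1$, and its sections extend to $W$. So $h^0(V,L)=0$, the bound (4.2.1) holds for $V$, and $h^0(V,L^m)\le N_m$ for $m\le M$. Passing to a subsequence, we may assume that
$$Q(m)=\lim h^0(V,L^m)\,m!/w^m$$
exists for every $m\geq0$.

In (1.0.1) for $V$, the degree of $h=\sum h_iT^i$ stays bounded along the sequence, and $\dim V/w\to1$. By induction on $i$, the ratios $h_i/w^i$ converge, say to $\bar h_i$, and
$$Q(m)=\sum_i\bar h_i\,m(m-1)\cdots(m-i+1).$$
Thus $Q$ is a polynomial. By (4.2.1) and (4.1.a) its degree is at most $j$, whatever $M$ is.

Moreover $0\le Q(m)\le3\sqrt M$ for $m=0,\dots,M$. Interpolation at $0,M/j,\dots,M$ gives $|Q(1)-Q(0)|\le C/\sqrt M$, with $C$ depending only on $j$. Since $Q(0)=1$ and $Q(1)=0$, this is false for large $M$. ∎

**Corollary (4.3).** *If $W$ is log Fano of index $\rho$ and dimension at most $\rho+c$, then $\dim\mathrm{Bs}|L|$ is bounded.*

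**Proof.** We use the ladder argument of [Am]. Let $\rho$ be large. If the threshold of $|L|$ with respect to $(W,\Delta)$ were at most 1, there would be a minimal lc centre in the base locus. By (1.1) and (4.2), the latter applied with $c+1$, some section of $L$ would be non-zero on it, which is absurd.

So $(W,\Delta+D)$ is plt for general $D\in|L|$, and $D$ is log Fano of index $\rho-1$. Since $H^1(W,\mathcal O)=0$, we have $\mathrm{Bs}|L|=\mathrm{Bs}|L_D|$. Repeat until the index, and with it the dimension, is bounded. ∎

We return to the situation (0.1).

**Proposition (4.4).** *The set $B=\mathrm{Bs}|L|\cap F$ has bounded dimension.*

**Proof.** We may assume that $r$ is large. Let $\psi$ be the map on $F\setminus B$ given by $R_1$, and put $\delta(v)=\dim\psi^{-1}\psi(v)$. We make two observations.

(i) Let $V\subset F$ be irreducible, with $f-\dim V$ and $\dim(V\cap B)$ bounded. Ampleness gives $\dim\psi(V)\ge\dim V-\dim(V\cap B)-1$. So $\delta$ is bounded at a general point of $V$.

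(ii) A line joining $v\notin B$ to $B$ is contracted by $\psi$. So $\dim(\mathrm{Loc}(v)\cap B)\le\delta(v)$.

Let $W\subset F$ be a minimal lc centre at the threshold of the ideal $m_z\mathcal O_X$, or $W=X$ if $Z$ is a point. By (1.1) with $t=0$ and by (4.3), observation (i) applies to $W$. This gives a point $v_0\notin B$ with $\delta(v_0)$ bounded.

Let $v'\in B$. By (1.2), $\mathrm{Loc}(v_0)\cap\mathrm{Loc}(v')$ has a component of dimension at least $2r-2-f$. By (ii) for $v_0$, observation (i) applies to it. So $\delta\le\kappa$ at its general point, with $\kappa$ bounded.

Consider the pairs $(v',v)\in B\times(F\setminus B)$ which are joined by a line and satisfy $\delta(v)\le\kappa$. Projecting to the two factors and using (ii), we get
$$\dim B+2r-2-f\le f+\kappa.$$
Hence $\dim B\le\kappa+2c+2$. ∎

**Lemma (4.5).** *For large $r$ there is a bounded $m_1>0$ such that $L^{m_1}$ is spanned near $F$.*

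**Proof.** Shrink $Z$ so that all fibers of $\mathrm{Bs}|L|\to Z$ have dimension at most $b$, with $b$ bounded. Let $t$ be the threshold of $|L|$, and suppose that $t<r-b-1$. Cut an lc centre at this threshold by pull-backs of general hyperplanes of $Z$. We get an lc pair with a minimal centre inside a fiber of the base locus. By (1.1) its dimension exceeds $b$, a contradiction.

So the sum of $r-b-2$ general members of $|L|$ is lc. Its minimal centre at a point $v\in B$ lies in each of these members. It therefore meets $F$ in dimension at most $d=b+c+2$.

Now cut this centre down to $v$ by the method of Angehrn and Siu [La, §10.4]. A centre not contained in $F$ is made smaller by a function in $m_z$, whose divisor is trivial. A centre of dimension $i$ in $F$ is made smaller by a divisor equivalent to $(i+\epsilon)L$. We obtain $\Theta\sim_{\mathbf Q}t'L$, with $t'<r+\binom{d+1}2$, for which $v$ is an isolated non-klt point. By Nadel vanishing, $L^m=K_X+(m+r)L$ is generated at $v$ for $m\ge\binom{d+1}2$. ∎

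## 5. The geometric fiber

(5.0) In this section and the next we assume that $L$ is spanned, and that $R$ is a complete intersection at the vertex of every positive dimensional fiber other than $F$. Choose $\sigma:X\to\mathbf P^f$ as in Section 3. It is finite on the fibers of $\varphi$.

Let $u:\Gamma\to F$ be a chain of $\delta$ lines, and let $M(u)$ be the scheme of maps $u':\Gamma\to X$ with $\sigma u'=\sigma u$. It is quasi-finite over $Z$. The scheme $\mathrm{Hom}(\Gamma,\mathbf P^f)$ has dimension $f+(f+1)\delta$ at $\sigma u$, so (1.2.1) gives
$$\dim_{[u]}M(u)\ge n-f-(c+1)\delta.\tag{5.0.1}$$
Thus, when $n-f$ is large, short chains move out of $F$ into fibers to which (3.3) applies. This use of curves which must leave the fiber comes from [AW2, §4].

We distinguish two cases:

- **Case A:** $n-f\le c_1$.
- **Case B:** $n-f>c_1$.

The constant $c_1$ is chosen large enough for the two dimension counts in Case B below. These involve only $c$ and the bounds in (3.3), so $c_1$ is bounded.

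**Lemma (5.1).** *The number of components $F_i$ of $F$ and their $L$-degrees are bounded. Each $F_i\cap F_j$ has a component $G_{ij}$ of dimension at least $2r-2-f$ and of bounded degree.*

**Proof.** Cut $X$ by $r-2c-3$ general linear combinations of the $\sigma_i$. We get a smooth variety $X'$ with nef value $2c+3$. By vanishing, sections of $L^m$ for $m\ge0$ extend from $X'$ to $X$. So $X'$ again satisfies (0.1), and its fiber $F'$ has bounded dimension. We claim that the restriction of $R_{c+1}$ to $F'$ has bounded dimension.

*Case A.* Here $\dim X'$ is bounded. By (1.4.b), the summands of $\Omega_{X'}$ on a line have degree at least $-2c-2$. Their total degree is $-2c-3$, so all have degree at most a bounded number $\kappa>0$.

Put $m=c+1$. Let a section of $L^m$ on $X'$ have multiplicity $\mu$ at $v\in F'$, and generic multiplicity $i$ along a line through $v$. Its $i$-jet is a non-zero section of $S^i\Omega_{X'}\otimes L^m$ on the line, vanishing to order at least $\mu-i$ at $v$. Hence $\mu-i\le m+i\kappa$. If $\mu>(\kappa+2)m$, then $i>m$, and the section vanishes on every line meeting this one. By (1.2) it vanishes on $F'$. So restrictions to $F'$ are determined by jets of bounded order at $v$, which proves the claim.

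*Case B.* Let $D_0$ be the bound in (3.3.c). If the claim fails with this bound, then $F'$ contains $D_0+1$ points imposing independent conditions on $R_{c+1}$. Join them by a chain of $2D_0$ lines in $F'$. By (5.0.1) the chain has small deformations in other fibers, and these stay in $X'$. The points remain independent, contrary to (3.3.c).

So $L^{c+1}$ embeds $F'$ in a projective space of bounded dimension. By (1.4.b) it is cut out there by equations of bounded degree. Bézout's theorem bounds the number and the degrees of its components, and of the components of their pairwise intersections.

The $G_{ij}$ exist by (1.2), applied to general points of $F_i$ and $F_j$. The $F_i$ and $G_{ij}$ have dimension greater than $r-2c-3$, so they survive the slicing with their degrees unchanged. ∎

**Proposition (5.2).** *Let $k$ be given, and let $r$ be large in terms of $c$ and $k$. After a linear change of the $\sigma_i$, the reduced scheme*
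$$\Lambda=F\cap\{\sigma_{k+1}=\dots=\sigma_f=0\}$$
*is mapped by $\sigma$ isomorphically onto $\mathbf P^k$.*

**Proof.** Let $f_i=\dim F_i$, and let $\pi_i:\mathbf P^f\dashrightarrow\mathbf P^{f_i}$ be a general projection. Then $F_i\to\mathbf P^{f_i}$ is finite of bounded degree $D_i$.

Consider the set of points with only one preimage in $F_i$. Since $L^{c+1}$ is very ample, it is defined by requiring the characteristic polynomial of every element of $R_{c+1}$ to have a single root. So it is cut out by forms of bounded degree. By Gaffney and Lazarsfeld [GL], a normal irreducible cover of $\mathbf P^{f_i}$ of degree $D_i\le f_i+1$ is totally ramified along a non-empty set of codimension at most $D_i-1$. Our set therefore has a component $\Sigma_i$ of bounded codimension, and hence of bounded degree.

The cones $\overline{\pi_i^{-1}(\Sigma_i)}$ and the varieties $\sigma(G_{ij})$, where $G_{ii}=F_i$, are boundedly many subvarieties of $\mathbf P^f$ of bounded degree and codimension. Over a point of their intersection each $F_i$ has exactly one point, and these points coincide.

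Each of these subvarieties $V$ contains the zero set of boundedly many forms of bounded degree. Indeed, choose coordinates so that $V$ is finite over the space of the first $\dim V+1$ of them. Each remaining coordinate satisfies a monic equation of bounded degree over that space. Take the remaining coordinates together with the non-leading coefficients of their equations.

The zero set of boundedly many forms of bounded degree contains a linear $\mathbf P^k$ when $f$ is large. Its reduced preimage in $F$ is finite and bijective over $\mathbf P^k$, hence isomorphic to it. ∎

## 6. The conormal bundle and the formal neighbourhood

We keep the assumptions (5.0), take $k\geq c+3$, and put $N=N_{\Lambda/X}$. Fix a line and a plane $\ell\subset\Pi\subset\Lambda$. The bounds in the next lemma do not depend on $k$.

**Lemma (6.1).** *The numbers $\varepsilon(\ell)$ and $\theta(N^*)$ are bounded.*

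**Proof.** Since $\theta(\Omega_\Lambda)=0$, we have
$$\theta(N^*)=\theta(\Omega_X|_\Pi)=\mathrm{ch}_2(\Omega_X)\cdot\Pi-r/2.$$

*Case A.* Let $v\in F_i$. The fiber of $\pi_i\sigma$ through $v$ has $f_i$ local equations, which generate an ideal of multiplicity at most $D_i$ in $\mathcal O_{F_i,v}$. Suppose their differentials on $X$ have rank $f_i-j$. Then we may take $j$ of them in $m_v^2$, and the multiplicity is at least $2^j$. Since $n-f_i$ is bounded, $\ker d\sigma$ has bounded dimension at every point of $F$.

By (1.4.b), the summands of $T_X|_\ell$ have degree at most $2c+2$. The same holds for the subsheaf $\ker d\sigma$, which has bounded rank. This bounds $\varepsilon(\ell)$.

On $\Pi$, the first jets of the $\sigma_i$ define a map $\mathcal O(-1)^{f+1}\to J^1(L)\otimes L^{-1}$ whose cokernel has bounded dimension at every point. The target is an extension of $\mathcal O$ by $\Omega_X$. Since $\dim\Pi=2$, general linear combinations give a subbundle $\mathcal O(-1)^j$ with quotient $\mathcal Q$ of bounded rank. Then $c_1(\mathcal Q)=j-r$ is bounded, and $\mathcal Q(2c+2)$ is spanned, because $J^1(L)\otimes L^{2c+1}\simeq J^1(L^{2c+2})$ is. A spanned bundle satisfies $0\le c_2\le c_1^2$. So $\theta(N^*)=\theta(\mathcal Q)$ is bounded.

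*Case B.* Let $u$ parametrize $\ell$. Near $[u]$ in $M(u)$, the cohomology of $u'^*T_X(-1)$ is computed by a map of vector bundles $V^0\to V^1$, with $\operatorname{rk}V^0-\operatorname{rk}V^1=r$. So $\varepsilon$ is the dimension of the kernel of a map $V^0\to V^1\oplus\mathcal O^{f+1}$. The locus $\{\varepsilon\ge j\}$ therefore has codimension at most $j(j+c+1)$ at each of its points.

Take $j$ one more than the bound in (3.3.a). If $\varepsilon(u)\ge j$, then by (5.0.1) this locus has positive dimension. It then contains a line in another fiber, a contradiction.

By (5.0.1) there is also a curve in $Z$ through $z$ over which all fibers are positive dimensional. Specializing along it, we get an effective cycle $\Xi$ on $F$, of some dimension $d\ge r-1$, which is a limit of cycles in other fibers. By (3.3.b),
$$\mathrm{ch}_2(\Omega_X)\cdot L^{d-2}\cdot\Xi=(\theta^\circ+r/2)\,L^d\cdot\Xi.$$
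Now $\Lambda$ is cut out in $F$ by $f-k\le d-2$ sections of $L$. So $L^{d-2}\cdot\Xi$ is represented by a cycle on $\Lambda$, and it equals $(L^d\cdot\Xi)[\Pi]$. Hence $\theta(N^*)=\theta^\circ$. ∎

(6.2) The sections $d\sigma_{k+1},\dots,d\sigma_f$ give a map $\tau:\mathcal O(-1)^{f-k}\to N^*$. The kernel of the induced map $H^0(N_\ell(-1))\to\mathbf C^{f-k}$ has dimension $\varepsilon(\ell)$. A summand $\mathcal O(a)$ of $N_\ell$ with $a\ge2$ contributes $a$ to this kernel. Also $\chi(N_\ell(-1))=r-k-1$, so
$$h^1(N_\ell(-1))\le\varepsilon(\ell)+c+1.$$
Thus the summands of $N^*_\ell$ other than $\mathcal O$ and $\mathcal O(-1)$ are bounded in number and degree.

We now fix $k$, large in terms of $c$, and then take $r$ large enough for (5.2). Both parts of (2.2) apply. So $N^*$ is the cohomology of a minimal split monad $\mathcal A\to\mathcal B\to\mathcal C$, with $\alpha=\operatorname{rk}\mathcal A$ and $\gamma=\operatorname{rk}\mathcal C$ bounded, and all summands of $\mathcal C$ have positive degree. We may assume $k>\alpha+\gamma+c+2$.

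Let $\mathcal I$ be the ideal of $\Lambda$ in $X$, and put
$$\hat H^i(m)=\varprojlim_j H^i(X,L^m\otimes\mathcal O/\mathcal I^j).$$

**Lemma (6.3).** *For all $m\in\mathbf Z$ we have $\hat H^0(m)=\hat R_m$, and $\hat H^i(m)=0$ for $0<i<k-c-1$.*

**Proof.** Let $K_\nu$ be the Koszul complex of $\sigma_{k+1}^\nu,\dots,\sigma_f^\nu$ on $X$, and let $X_\nu$ be their zero scheme. The complex has length $f-k$, and $r-1-(f-k)\ge k-c-1$. By (1.4.a), the hypercohomology of $K_\nu\otimes L^m$ is $\bigl(R/(\sigma_{k+1}^\nu,\dots,\sigma_f^\nu)\bigr)_m$ in degree 0, and it vanishes for $0<i<k-c-1$.

On a noetherian scheme the higher Koszul homology is pro-zero in $\nu$. So the same description holds for the inverse system $H^i(X_\nu,L^m)$. The ideals $(\sigma_{k+1}^\nu,\dots,\sigma_f^\nu)+m_z^\mu\mathcal O_X$ are cofinal with the powers of $\mathcal I$. Apply the theorem on formal functions to $X_\nu\to Z$, and pass to the limit in $\nu$ using (1.3). ∎

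**Lemma (6.4).** $\mathcal C=0$.

**Proof.** The bundle $\mathcal I^j/\mathcal I^{j+1}=S^jN^*$ is quasi-isomorphic to the $j$-th symmetric power of the monad. This complex has the split terms
$$\Lambda^a\mathcal A\otimes S^{j-a-b}\mathcal B\otimes\Lambda^b\mathcal C$$
in degree $b-a$. So for $i<k-\alpha$ the group $H^i(S^jN^*(m))$ is the cohomology of the complex of global sections.

Suppose that $\gamma>0$, and put $m=-c_1(\mathcal C)$. We read off three facts.

1. $H^{\gamma+1}(S^jN^*(m))=0$ for all $j$, as there is no term in that degree.
2. $H^\gamma(S^\gamma N^*(m))=\mathbf C$. Indeed, the last term is $\Lambda^\gamma\mathcal C(m)=\mathcal O$, and the differential has no non-zero constant entries.
3. $H^{\gamma-1}(S^jN^*(m))=0$ for $j<\gamma$. The only term in that degree is $\Lambda^{\gamma-1}\mathcal C(m)=\mathcal C^*$, for $j=\gamma-1$, and it has no sections.

By the second and third facts, $H^\gamma(L^m\otimes\mathcal O/\mathcal I^{\gamma+1})\ne0$. By the first, its elements lift to all higher neighbourhoods. So $\hat H^\gamma(m)\ne0$, contrary to (6.3). ∎

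**Proposition (6.5).** *Under the assumptions (5.0), if $r$ is large in terms of $c$, then $R_{\mathfrak m}$ is a complete intersection.*

**Proof.** Now $N^*=\mathcal B/\mathcal A$. The complexes in the proof of (6.4) show that $H^1_*(S^jN^*)=0$, and that $H^0_*(S^jN^*)$ is the cokernel of $H^0_*(\mathcal A\otimes S^{j-1}\mathcal B)\to H^0_*(S^j\mathcal B)$.

By (6.3), the filtration of $\hat R$ by order of vanishing along $\Lambda$ is complete in each degree. Its associated graded ring is
$$\bigoplus_jH^0_*(S^jN^*)=P/(\rho_1,\dots,\rho_\alpha),\qquad P=\mathbf C[\sigma_0,\dots,\sigma_k,\zeta_1,\dots,\zeta_\beta].$$
Here the $\zeta_i$ correspond to the $\beta$ summands of $\mathcal B$. The $\rho_i$ correspond to the summands of $\mathcal A$ and are linear in $\zeta$.

Lift the $\zeta_i$ to homogeneous elements of $\hat R$. Successive approximation gives a strict surjection $\hat P\to\hat R$, where $\hat P$ is the $\zeta$-adic completion in each degree. It also shows that the kernel is generated by $\alpha$ elements with initial forms $\rho_i$.

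As in (1.3), $\hat P=P\otimes_{P_0}\hat P_0$. At its vertex this ring is regular of dimension $k+1+\beta$. Since $\beta-\alpha=n-k$, we have $k+1+\beta-\alpha=n+1=\dim R_{\mathfrak m}$. So the $\alpha$ equations form a regular sequence. ∎

## 7. The geometry of the contraction

(7.1) **The ring $R_{\mathfrak m}$ is a complete intersection when $L$ is spanned.** Let $r$ be large. The locus where $Y$ is not a complete intersection is closed and invariant, so its image $Z_0\subset Z$ is closed. A point lies in $Z_0$ exactly when its fiber is positive dimensional and $R$ is not a complete intersection at its vertex.

Suppose that $Z_0\ne\emptyset$. For a general hyperplane section $\{h=0\}$ of $Z$, the preimage in $X$ is smooth. By (1.4.a) its ring is $R/hR$. So it is a contraction with the same nef value, and its bad set is $Z_0\cap\{h=0\}$. After $\dim Z_0$ such cuts, $Z_0$ is finite and non-empty. Near one of its points (5.0) holds, and (6.5) gives a contradiction.

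(7.2) **The general case.** Take $b$ and $m_1$ from (4.4) and (4.5). Let $\tilde X\to X$ be the cyclic cover defined by a general section $\omega\in R_{m_1}$. It is smooth. The Stein factorization of $\tilde X\to Z$ is a good contraction with nef value $r-m_1+1$ and with fibers of the same dimension. Its ring is
$$\tilde R=R[T]/(T^{m_1}-\omega),\qquad\deg T=1.$$
The new section $T$ lowers the dimension of the base locus in the fiber.

After at most $b+1$ such covers $L$ is spanned, and $c$ has increased by a bounded amount. By (7.1) the resulting ring is a complete intersection at its vertices. It is flat over $R$, and the complete intersection property descends along flat local maps [Av]. So $R_{\mathfrak m}$ is a complete intersection. The presentation $(*)$ and the bounds of the Theorem now follow from (3.1) and (3.2).

**Lemma (7.3).** *Let $j$ be bounded and $r$ large. Then any $j$ of the variables in $(*)$ form a regular sequence, and the quotient is normal at the vertex.*

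**Proof.** We work in the completion at the vertex. The singular locus of $Y$ lies in $\{x=0\}$, which has codimension $p-e=r+\deg h+\sum b_l\ge r$, with $h$ as in (3.2).

Suppose that the variables form a regular sequence, and let $Y_j$ be their zero scheme. At a singular point of $Y_j$ there is $\lambda\in\mathbf P^{e-1}$ such that $\sum\lambda_ig_i$ has vanishing derivatives in all the other variables. Impose the $j$ missing derivatives as further equations on the pair (point, $\lambda$). They hold over the vertex, since the $g_i$ have no linear terms, and their solutions lie over $\operatorname{Sing}Y$. Hence
$$\dim\operatorname{Sing}Y_j\le\dim\operatorname{Sing}Y+j+e-1.$$
So $\operatorname{Sing}Y_j$ has codimension at least $r-2j-e+1\ge2$ in $Y_j$. By Serre's criterion $Y_j$ is normal, hence integral. Any further variable is therefore a non-zero divisor on it, and the lemma follows by induction. ∎

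(7.4) **End of the proof of the Theorem.** The fiber over a point of $Z$ is positive dimensional exactly when all products $R_mR_{-m}$, $m>0$, vanish at that point. So $S$ is the fixed locus $\{x=y=0\}$ of $Y$, and $E=\{y=0\}$. All $g_j$ have positive degree, so they lie in the ideal $(x)$. Hence $\hat{\mathcal O}_{S,z}=\mathbf C[[t]]$. By (7.3), $E$ is normal of codimension $q$.

If $q=0$, then $Z=S$, and $(*)$ presents $X$ as a complete intersection in $Z\times\mathbf P(a_1,\dots,a_p)$.

If $q=1$, adjoin a root $v=y_1^{1/b_1}$. The part of degree zero of the new ring has coordinates $\xi_i=x_iv^{a_i}$ and $t$, with equations $v^{d_j}g_j=g_j(\xi,1,t)$. The whole ring is the extended Rees algebra of the filtration giving $\xi_i$ weight $a_i$. Taking $\mu_{b_1}$-invariants gives the second row of the table.

If $q\ge2$, then $\varphi$ is small. Since $K_X\sim-rL$, its flip is $\operatorname{Proj}\bigoplus_{m\ge0}R_{-m}=\{g=0,\ y\ne0\}/\mathbf C^*$. The locus over $S$ is $\{x=0\}$, on which all $g_j$ vanish identically. So it equals $S\times\mathbf P(b_1,\dots,b_q)$. ∎

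**Remark (7.5).** If $L$ is spanned, or if $q=0$, then $m_z\mathcal O_X=(y,t)\mathcal O_X$. The scheme theoretic fiber is then $\{g(x,0,0)=0\}\subset\mathbf P(a_1,\dots,a_p)$.

(7.6) **Proof of the Corollary.** All fibers have dimension at most $n\le r+c$, so the Theorem applies at every point of $S$. By (1.2), $n-q=\dim E\ge s+r-1$, and so $q+s\le c+1$. Apply (7.3) to all the variables $y$ and $t$. Then $t$ is a regular sequence on $\hat R/(y)$, which makes $E\to S$ flat. The fiber is the Proj of $\mathbf C[x]/(g(x,0,0))$, and this ring is a normal complete intersection. ∎
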